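\documentclass[oneside,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Gpl}{\Gamma^{\mathrm{pl}}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\KSp}{\mathrm{KSp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cn}{\langle 1\rangle}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
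\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{A plectic action on the stable cohomology of Hilbert--Siegel varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let \(F\) be a totally real field and \(p\) an odd prime unramified in \(F\). We compute the Galois action on the \(p\)-completed stable homotopy type of the moduli of principally polarised abelian varieties with real multiplication by \(F\). For \(F=\Q\) this answers, at every odd prime, the question of Feng, Galatius and Venkatesh about the action on the stable homology of \(\Sp_{2g}(\Z)\). For general \(F\) we show that the action extends to the plectic Galois group. This proves the conjecture of Nekov\'a\v{r} and Scholl for these moduli spaces in the stable range, with torsion coefficients and on the level of complexes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

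The cohomology of a symplectic arithmetic group is independent of the rank in low degrees, and with \(p\)-adic coefficients it carries a Galois action coming from the moduli of abelian varieties. Rationally this stable Galois representation is easy to describe. Integrally it is the subject of two problems. Feng, Galatius and Venkatesh \cite[\S1.1]{FGV} ask what the action is in the case of \(\Sp_{2g}(\Z)\). Over a totally real field, Nekov\'a\v{r} and Scholl \cite{NS} predict that it is the restriction of an action of a much larger group. We solve the first problem for odd \(p\), and the second in the stable range for all but finitely many \(p\).

We take \(\Qb\subset\C\), write \(\Gamma_k=\Gal(\Qb/k)\) and \(\Sigma_k=\Hom(k,\Qb)\) for a subfield \(k\), and denote complex conjugation by \(c\). Fix a totally real field \(F\subset\Qb\) of degree \(d\) with ring of integers \(\cO\). \emph{Throughout, \(p\) is an odd prime which is unramified in \(F\)}, and \(\chi\) is the \(p\)-adic cyclotomic character. The two objects of interest are the following.
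\begin{enumerate}
\item The Hilbert--Siegel stack \(\cA_g\) over \(\Q\). It classifies principally polarised abelian schemes of dimension \(gd\) with an action of \(\cO\) fixed by the Rosati involution. The orbifold \(\cA_g(\C)\) is a classifying space for \(\Sp_{2g}(\cO)\), and its homology in degree \(m\) is stable once \(g\geq 2m+5\) (see \cite{Charney} and \cite[Theorem 6.1]{MvdK}).
\item The plectic Galois group \(\Gpl\cong\Gamma_F^d\rtimes S_d\). It consists of the permutations of the set \(\Gamma_\Q\) which commute with right multiplication by \(\Gamma_F\), and it contains \(\Gamma_\Q\) as the group of left translations.
\end{enumerate}

\medskip
\textbf{Earlier work.} The plectic conjecture \cite[Conjecture 6.1]{NS} concerns Shimura varieties whose group is obtained by restriction of scalars from \(F\). It asks for a natural lift of the \'etale cohomology complex to the derived category of representations of a plectic reflex group, which in the Hilbert--Siegel case is all of \(\Gpl\).\footnote{We use the PEL form of these varieties. The group attached to \(\cA_g\) is the subgroup of \(\mathrm{Res}_{F/\Q}\mathrm{GSp}_{2g}\) on which the similitude factor is rational.} Li-Huerta proved analogues over function fields and over local fields \cite{LH1,LH2}. Over number fields, the main results for the global group concern Hilbert modular varieties. They treat intersection cohomology with rational coefficients \cite{NS}, extension classes \cite{DS}, CM points and connected components \cite{Nekovar,Leonhardt}, and a localisation of locally analytic completed cohomology \cite{JP}. We know of no earlier result for the global plectic group on the torsion cohomology of symplectic groups of higher rank.

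For \(F=\Q\), Feng, Galatius and Venkatesh pass from homology to the homotopy groups \(\KSp_i(\Z;\Z_p)\) of the symplectic \(K\)-theory spectrum. They prove that \(\KSp_{4k-2}(\Z;\Z_p)\) is a universal extension of \(\Z_p(2k-1)\) by a trivial representation. Their method is to generate these groups by classes coming from abelian varieties with complex multiplication by cyclotomic fields, and we use the same kind of classes. Their theorem does not determine the action on stable homology, because a self-map of a spectrum is not in general determined by its effect on homotopy groups.

\medskip
\textbf{The results.} Let \(\KSp\) be the symplectic \(K\)-theory spectrum of \(\cO\), and let \(\bK\) be the \(p\)-completion of its connected cover. The space \(\Omega^\infty\bK\) is the \(p\)-completion of \(B\Sp_\infty(\cO)\), so it carries all of the stable \(p\)-adic homology and cohomology. The stacks \(\cA_g\) give \(\bK\) a continuous action of \(\Gamma_\Q\) (\S5).

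\begin{theorem}\label{main}
The action of \(\Gamma_\Q\) on \(\bK\) extends to a continuous action of \(\Gpl\). Consequently, for \(k\geq1\) and \(g\geq 2m+5\), the complex
\[ \tau_{\leq m}R\Gamma_{\textup{\'et}}(\cA_{g,\Qb},\Z/p^k)\in D^+(\Gamma_\Q,\Z/p^k) \]
lifts to \(D^+(\Gpl,\Z/p^k)\).
\end{theorem}

The extension is compatible with Nekov\'a\v{r}'s plectic conjugation of CM abelian varieties (Theorem \ref{compat}), and we can write down how each element acts. Let \(L\) denote \(K(1)\)-localisation at \(p\). We will see that \(\bK\) is the connected cover of
\begin{equation}\label{split}
L\KSp\simeq\bS\vee X\vee\bigvee_{\sigma\in\Sigma_F}\KU^-_\sigma .
\end{equation}
Here \(\bS\) is the \(K(1)\)-local sphere, \(\bS\vee X\) is the part of \(LK(\cO)\) fixed by duality, and \(\KU^-_\sigma\) is a copy of the summand \(\KU^-\) of \(p\)-adic complex \(K\)-theory on which the Adams operation \(\psi^{-1}\) is \(-1\).

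Let \(E_\infty=F(\mu_{p^\infty})\), and let \(H\) be its maximal unramified abelian pro-\(p\) extension on whose Galois group \(c\) acts by inversion. In \S4 we attach a map \(\theta(x):\KU^-\to X\) to each \(x\in\Gal(H/E_\infty)\), by letting roots of unity act on ideals. For \(w\in\Gamma_\Q\) put \(c_w=w^{-1}cw\). A product of two such elements fixes \(E_\infty\).

\begin{theorem}\label{formula}
Let \(\gamma\in\Gpl\), for instance \(\gamma\in\Gamma_\Q\). Up to homotopy, \(\gamma\) acts on \eqref{split} as follows.
\begin{enumerate}
\item Its restriction to \(\bS\vee X\) is the inclusion.
\item Given \(\sigma\in\Sigma_F\), choose \(w\in\Gamma_\Q\) with \(w|_F=\sigma\) and \(\chi(w)=1\). The restriction of \(\gamma\) to \(\KU^-_\sigma\) is
\[ \Big(\tfrac12\,\theta(c_w\,c_{\gamma(w)}),\ \psi^{\chi(\gamma(w))}\Big):\KU^-_\sigma\longrightarrow X\vee\KU^-_{\gamma\sigma}. \]
\end{enumerate}
In particular the action on \(H_*(\Sp_\infty(\cO),\Z_p)\) factors through \(\Gal(H/F)^d\rtimes S_d\).
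\end{theorem}

The term \(\theta\) is visible already on homotopy groups.

\begin{corollary}\label{cor}
For odd \(j\geq1\) there is an exact sequence of \(\Gpl\)-modules
\[ 0\to K_{2j}(\cO)\otimes\Z_p\to\KSp_{2j}(\cO;\Z_p)\to\bigoplus_{\sigma\in\Sigma_F}\Z_p(j)\to0 . \]
The action on the first term is trivial, and this term is generated by the elements \((\tau-1)v\) with \(\tau\in\Gamma_{E_\infty}\) and \(v\in\KSp_{2j}(\cO;\Z_p)\).
\end{corollary}

The first term is non-zero whenever \(p\) divides the numerator of \(\zeta_F(-j)\) (see \cite{Weibel}), and then the sequence does not split. For \(F=\Q\) the corollary is contained in the main theorem of \cite{FGV}.

The central step of the proof is Theorem \ref{detect}: away from the summand \(\bS\), a self-map of \(L\KSp\) is determined by its restrictions to the classifying spaces of cyclic automorphism groups of CM points. The main theorem of complex multiplication then gives the formula for \(\Gamma_\Q\). Finally, a parity argument shows that there is no obstruction to passing from homotopy classes to coherent actions. We prove nothing outside the stable range, or at primes dividing twice the discriminant of \(F\).

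\section{Half-transfers and CM points}

The group \(\Gpl\) acts on \(\Sigma_E=\Gamma_\Q/\Gamma_E\) for every \(E\supset F\). For \(\gamma\in\Gpl\) and \(\sigma\in\Sigma_F\) there is a unique \(\gamma_\sigma\in\Gamma_\Q\) such that
\begin{equation}\label{local}
\gamma(w)=\gamma_\sigma w\quad\text{whenever } w|_F=\sigma .
\end{equation}

For \(n\geq1\) let \(C_n\subset\Qb^\times\) be the group of \(p^n\)-th roots of unity, regarded as an abstract group, and let \(E_n=F(C_n)\). Since \(p\) is unramified in \(F\), we have \(\Gal(E_\infty/F)=\Z_p^\times\), every prime of \(F\) above \(p\) is totally ramified in \(E_\infty\), and the ring of integers of \(E_n\) is \(R_n=\cO\otimes\Z[\zeta_{p^n}]\). The different of \(E_n/F\) is principal.

A \emph{CM pair} of level \(n\) consists of a CM type \(\Phi\subset\Sigma_{E_n}\) and a class \(\fa\in\Pic(R_n)\). Such pairs classify abelian varieties over \(\Qb\) with complex multiplication by \(R_n\). We write \(A(\Phi,\fa)\) for the one with complex points \(\C^\Phi/\fa\).

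Choose lifts \(w_\phi\in\Gamma_\Q\) of the embeddings \(\phi\in\Sigma_{E_n}\) with \(w_{\bar\phi}=cw_\phi\). For \(\gamma\in\Gpl\) put
\[ a_\phi(\gamma)=w_{\gamma\phi}^{-1}\,\gamma(w_\phi)\in\Gamma_{E_n}. \]
We send elements of \(\Gamma_{E_n}\) to \(\Pic(R_n)\) by class field theory, with a geometric Frobenius going to the class of its prime. Since \(\bar\phi=\phi\circ c\) and \(c\in\Gamma_F\), the set \(\gamma\Phi\) is again a CM type.

\begin{definition}
The conjugate of a CM pair by \(\gamma\in\Gpl\) is
\[ \gamma(\Phi,\fa)=\Big(\gamma\Phi,\ \fa\cdot\prod_{\phi\in\Phi}a_\phi(\gamma)\Big). \]
\end{definition}

For \(\gamma\in\Gamma_\Q\) the product is Tate's half-transfer. Its extension to \(\Gpl\) is due to Nekov\'a\v{r} \cite{Nekovar}. The expression used here, and its independence of the \(w_\phi\), are from \cite[Proposition 3.2 and Theorem 3.4]{Blake}. We need the following part of the main theorem of complex multiplication over \(\Q\).

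\begin{proposition}[Tate, Deligne]\label{tate}
For \(\tau\in\Gamma_\Q\), the conjugate of \(A(\Phi,\fa)\) by \(\tau\) is \(R_n\)-linearly isomorphic to \(A(\tau(\Phi,\fa))\).
\end{proposition}
\begin{proof}
See \cite[\S4]{Milne}, and forget the polarisation and the torsion points.
\end{proof}

\begin{proposition}\label{full}
For \(\gamma\in\Gpl\), the class of \(\prod_{\phi\in\Sigma_{E_n}}a_\phi(\gamma)\) lies in the image of \(\Pic(\cO)\to\Pic(R_n)\).
\end{proposition}
\begin{proof}
Replacing each \(w_\phi\) by \(w_\phi e_\phi\), with arbitrary \(e_\phi\in\Gamma_{E_n}\), multiplies the product by \(\prod e_{\gamma\phi}^{-1}e_\phi=1\) in \(\Gamma_{E_n}^{ab}\). So we may use representatives \(s_\sigma t_y\), where the \(s_\sigma\) represent \(\Gamma_\Q/\Gamma_F\) and the \(t_y\) represent \(\Gamma_F/\Gamma_{E_n}\), as in \cite[Proposition 2.3]{Blake}. Write \(\gamma(s_\sigma)=s_{\gamma\sigma}h_\sigma\). The factors above \(\sigma\) are then \(t_{h_\sigma y}^{-1}h_\sigma t_y\), and their product is the transfer of \(h_\sigma\in\Gamma_F\). Transfer corresponds to extension of ideals.
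\end{proof}

The variety \(A(\Phi,\fa)\) need not have a suitable principal polarisation. Since \(p\) is odd, Zarhin's trick \cite{Zarhin} repairs this at no cost.

\begin{proposition}\label{zarhin}
Let \(A=A(\Phi,\fa)\). There is a principally polarised abelian variety \(Z\) over \(\Qb\), with an action of \(R_n\) on which the Rosati involution is complex conjugation, and an \(R_n\)-linear exact sequence
\[ 0\to A^4\to Z\to(A^\vee)^4\to0 . \]
Here \(a\in R_n\) acts on \(A^\vee\) as the dual of \(\bar a\). For any such \(Z\), the representation \(\Lie Z\) is the sum of eight copies of each \(\phi\in\Phi\), and \(\det_{R_n}H_1(Z(\C),\Z)\) is \((\fa\bar\fa^{-1})^4\) times a class from \(\Pic(\cO)\).
\end{proposition}
\begin{proof}
Choose an \(R_n\)-linear polarisation \(\lambda:A\to A^\vee\), an integer \(N\) killing its kernel, and \(q\in M_4(\Z)\) with \(q^tq\equiv-1\bmod N\). The subgroup \(\{(qx,x):x\in(\ker\lambda)^4\}\) of \(A^8\) is \(R_n\)-stable and maximal isotropic for the product polarisation. Take \(Z\) to be the quotient. The last assertions hold because \(A^\vee\) has type \(\Phi\), and its lattice is \(\bar\fa^{-1}\) times the inverse different of \(E_n/\Q\).
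\end{proof}

We call any such \(Z\) a \emph{Zarhin variety} of \((\Phi,\fa)\). It is a point of some \(\cA_g(\Qb)\) with \(g\geq8\), and \(C_n\) acts on it by automorphisms. By Proposition \ref{tate}, its conjugate by \(\tau\in\Gamma_\Q\) is a Zarhin variety of \(\tau(\Phi,\fa)\).

\section{The symplectic \(K\)-theory spectrum}

We write \([-,-]\) for homotopy classes of maps of spectra and \(W\cn\) for the connected cover of \(W\). If \(W,W'\) are \(K(1)\)-local then \(L(W\cn)=W\), so
\begin{equation}\label{cover}
[\Sigma^iW\cn,W'\cn]=[\Sigma^iW,W']\qquad(i\geq0).
\end{equation}
Let \(\KU\) be \(p\)-adic complex \(K\)-theory, with Bott class \(\beta\). Recall (see \cite{Mitchell}) that \([\Sigma\KU,\KU]=0\) and that \([\KU,\KU]\) is the algebra \(\Lambda=\Z_p[[\Z_p^\times]]\) of Adams operations. This algebra acts on \(\pi_{2j}\KU\) through the character \(\chi^j:\psi^u\mapsto u^j\), and the characters with \(j>0\) have no common kernel. The involution \(\psi^{-1}\) splits \(\KU\) as \(\KU^+\vee\KU^-\). The homotopy of \(\KU^-\) lies in degrees \(2\bmod4\), we have \(\Sigma^2\KU^-\simeq\KU^+\), and \([\KU^\pm,\KU^\mp]=0\).

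We use two results about the algebraic \(K\)-theory of \(\cO\).
\begin{itemize}
\item[(K1)] (Thomason \cite{Thomason}, Rost--Voevodsky, Borel; see \cite{Weibel}.) In positive degrees \(\pi_{2j-1}LK(\cO)=H^1(\cO[1/p],\Z_p(j))\) and \(\pi_{2j-2}LK(\cO)=H^2(\cO[1/p],\Z_p(j))\). In degrees at least \(2\) these are the \(p\)-completed \(K\)-groups. They are finite for even \(j\geq2\).
\item[(K2)] (Dwyer--Mitchell \cite[Theorem 1.7]{DM}.) We have \(\KU^0(LK(\cO))=\Z_p\), and \(\KU^{-1}(LK(\cO))\) is the Galois group of the maximal abelian pro-\(p\) extension of \(E_\infty\) unramified outside \(p\). By a theorem of Iwasawa this is a finitely generated \(\Lambda\)-module of projective dimension at most one \cite[\S11.3]{NSW}.
\end{itemize}

Duality of projective modules is an involution of \(LK(\cO)\). Let \(K^+\) be its \(+1\)-eigenspectrum. Duality negates the Bott element, so it acts on the groups of weight \(j\) in (K1) by \((-1)^j\). Hence for \(i>0\) the group \(\pi_iK^+\) is finite, and it vanishes if \(i\equiv0,1\bmod4\).

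Choose a prime \(\mathfrak l\) of \(F\) whose norm topologically generates \(\Z_p^\times\). By Quillen's computation for finite fields, the unit \(\bS\to LK(\cO/\mathfrak l)\) is an equivalence. Reduction modulo \(\mathfrak l\) therefore splits the unit of \(K^+\). We obtain \(K^+=\bS\vee X\), where \(X\) is the fibre of reduction. Put
\[ Y=X\vee\bigvee_{\sigma\in\Sigma_F}\KU^-_\sigma,\qquad N=[\KU,Y]. \]

\begin{proposition}\label{resolution}
The spectrum \(Y\) has the following properties.
\begin{enumerate}
\item \([\Sigma Y,Y]=0\), and \(\pi_iY=0\) for positive \(i\not\equiv2\bmod4\).
\item \(N\) is a finitely generated \(\Lambda\)-module, and evaluation on \(\beta^j\) gives \(N\otimes_{\Lambda,\chi^j}\Z_p\cong\pi_{2j}Y\).
\item A map \(f:Y\to Y\) with \(f\circ N=0\) is null.
\end{enumerate}
\end{proposition}
\begin{proof}
By (K2), \(\KU^0X=0\) and \(\KU^{-1}X\) is finitely generated of projective dimension at most one. A choice of generators gives a map \(X\to\Sigma^{-1}\KU^a\). Its cofibre has finitely generated projective \(K\)-cohomology, concentrated in odd degree, and so is a retract of some \(\Sigma^{-1}\KU^b\). Rotating, we present \(X\) as the cofibre of a map between retracts of finite sums of \(\KU\).

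This map respects the splitting into \(+\) and \(-\) parts. The cofibre of the \(+\) part is a summand of \(X\) with homotopy only in degrees \(0,1\bmod4\). It therefore has no homotopy in positive degrees, and being \(K(1)\)-local it is zero. After adding the \(\KU^-_\sigma\) we get a cofibre sequence
\begin{equation}\label{res}
P_1\to P_0\to Y
\end{equation}
in which \(P_0\) and \(P_1\) are retracts of finite sums of \(\KU^-\).

For \(i>0\) the kernel of \(\pi_iP_1\to\pi_iP_0\) is torsion-free and is a quotient of the finite group \(\pi_{i+1}X\), so it vanishes. This gives the statement about \(\pi_iY\). It also shows that \([\KU,P_1]\to[\KU,P_0]\) is injective, because these maps are detected on positive homotopy groups. Thus \([\Sigma\KU,Y]=0\), and \(N\) is the cokernel of this injection. Assertion (2) follows by right exactness, and we also get \([\KU^+,Y]=0\).

Now map \eqref{res} into \(Y\). The group \([\Sigma Y,Y]\) lies between \([\Sigma^2P_1,Y]=0\) and \([\Sigma P_0,Y]=0\), which completes (1). Since \([\Sigma P_1,Y]=0\), the map \([Y,Y]\to[P_0,Y]\) is injective. This proves (3).
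\end{proof}

Let \(B_n=\Sigma^\infty BC_n\) and \(B_\infty=\varinjlim B_n\). Let \(\varepsilon\in\pi_2(B_1;\Z/p)\) be the Bott element, whose powers we form in the ring spectrum \(\Sigma^\infty_+BC_1\) as in \cite[\S2]{FGV}. The inclusion \(\bigcup C_n\subset\C^\times\) gives a map \(s:LB_\infty\to\KU\). The next statement is a \(K(1)\)-local form of Snaith's theorem \cite{Snaith}.

\begin{proposition}\label{snaith}
The map \(s\) has a section \(\iota:\KU\to LB_\infty\) such that, for every \(j\geq1\), the reduction of \(\iota(\beta^j)\) modulo \(p\) is the image of \(\varepsilon^j\).
\end{proposition}
\begin{proof}
The spectrum \(LB_\infty\) is the reduced summand of the ring spectrum \(\mathcal R=L\Sigma^\infty_+\C P^\infty\). The completed \(K\)-homology of \(\mathcal R\) is the ring of continuous functions \(\Z_p\to\Z_p\), and \(s\) induces restriction to \(\Z_p^\times\). The reduced part consists of the functions vanishing at \(0\). It is a completed sum of coinduced \(\Z_p^\times\)-modules, one for each orbit \(p^i\Z_p^\times\), so it has no higher cohomology. By descent from \(\KU\) to \(\bS\), the group \(\pi_{2j}LB_\infty\) is the module of continuous functions with \(f(0)=0\) and \(f(ux)=u^jf(x)\) for \(u\in\Z_p^\times\).

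The characteristic function of \(\Z_p^\times\) is therefore an idempotent \(e\in\pi_0\mathcal R\). The map \(s:e\mathcal R\to\KU\) is an isomorphism on \(K\)-homology, and we let \(\iota\) be its inverse. The generator \(b\) of \(\pi_2\Sigma^\infty\C P^\infty\) is the function \(x\). It maps to \(\beta\) and reduces to the image of \(\varepsilon\). Finally \(b^j-\iota(\beta^j)=(1-e)b^j\) is the restriction of \(x^j\) to \(p\Z_p\), and so is divisible by \(p\).
\end{proof}

The first homology of a point of \(\cA_g(\C)\) is a projective \(\cO\)-module with a perfect alternating form valued in the inverse different of \(F\). By Hecke's theorem the class of the different is a square. After tensoring with a fixed square root we may take the form to be \(\cO\)-valued, and it is then isomorphic to the standard form on \(\cO^{2g}\). This gives equivalences \(\cA_g(\C)\simeq B\Sp_{2g}(\cO)\) which take products to orthogonal sums. The group completion of their disjoint union is \(\KSp\).

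Forgetting the form gives a map \(L\KSp\to K^+\). For each \(\sigma\in\Sigma_F\), the \(\sigma\)-eigenbundle of \(\Lie A\) gives a map \(L\KSp\to\KU\to\KU^-_\sigma\). For \(\phi\in\Sigma_{E_n}\) with \(\phi|_F=\sigma\), the character \(\phi|_{C_n}\) gives a map
\[ h(\phi):B_n\to\KU\to\KU^-_\sigma\subset Y,\qquad\text{and we have}\quad h(\bar\phi)=-h(\phi). \]
For \(\cO=\Z\) the following splitting is deduced in \cite{FGV} from work of Karoubi.

\begin{proposition}\label{splitting}
These maps give an equivalence \(L\KSp\simeq\bS\vee Y\), and \(\bK=(L\KSp)\cn\).
\end{proposition}
\begin{proof}
By \cite[Theorem 1]{CDH} the hyperbolic map sits in a fibre sequence \(K(\cO)_{h\Z/2}\to\KSp\to\mathrm L\), where \(\mathrm L\) is the connective skew-symmetric \(L\)-theory spectrum of \(\cO\). After inverting \(2\), the forgetful map splits this sequence. The \(L\)-groups of finite fields are \(2\)-primary torsion, so by \cite[Theorems 6 and 7]{CDH} the groups \(\pi_i\mathrm L[1/2]\) agree with those of \(F\). They are \(W(F)[1/2]=\Z[1/2]^d\) for \(i\equiv2\bmod4\), and zero otherwise.

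By (K1), and because duality is \(-1\) on \(K_1(\cO)\), the group \(\pi_i\bK\) is therefore the finite group \(\pi_iK^+\), with an extra summand \(\Z_p^d\) when \(i=2j\) and \(j\) is odd. It remains to show that \(\pi_{2j}\bK\to\bigoplus\pi_{2j}\KU^-_\sigma\) is onto modulo \(p\) for such \(j\). Note that \(\pi_{2j}(\bK)/p=\pi_{2j}(\bK;\Z/p)\), since \(\pi_{2j-1}\bK=0\).

Take CM types of \(E_1\) which differ only by replacing some \(\phi\) above \(\sigma\) with \(\bar\phi\). Their Zarhin varieties give two maps \(B_1\to\bK\). The image of their difference in \(\bigvee\KU^-_\sigma\) is \(16h(\phi)\), which sends \(\varepsilon^j\) to a unit multiple of \(\beta^j\) in the \(\sigma\)-component.
\end{proof}

Let \(r:L\KSp\to\bS\) be the first projection, whose fibre is \(Y\). Let \(u:\bS\to L\KSp\) be the map given by the generator of \(\pi_0\KSp=\Z\). The hyperbolic plane is free of rank two and \(\pi_0\KU^-=0\), so \(u\) is twice the inclusion of the first summand.

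\section{The CM classes}

A projective \(R_n\)-module \(M\) of finite rank is a representation of \(C_n\) on a projective \(\cO\)-module. It therefore defines a map
\[ t(M):B_n\to LK(\cO)\to X\subset Y, \]
where the second arrow is the projection onto the summand \(X\).

\begin{proposition}\label{t}
The class \(t(M)\) depends only on \(\det M\), and \(t:\Pic(R_n)\to[B_n,X]\) is a homomorphism. It satisfies \(t(\bar\fa)=-t(\fa)\), and so vanishes on classes from \(\Pic(\cO)\). The restriction of \(t(\fa)\) to \(B_{n-1}\) is \(t(N_{E_n/E_{n-1}}\fa)\).
\end{proposition}
\begin{proof}
The map \(B_n\to K(\cO)\) attached to a representation is additive in exact sequences. For a permutation representation it factors through the sphere spectrum, so its projection to \(X\) is zero. The sequence
\[ 0\to\cO[C_n/C_1]\to\cO[C_n]\to R_n\to0 \]
of modules over the group ring now gives \(t(R_n)=0\). The first sentence follows from the structure theory of modules over a Dedekind ring. So does the last, because \(R_n\) is free over \(R_{n-1}\) and the determinant of \(\fa\) over \(R_{n-1}\) is then its norm.

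The contragredient of \(\fa\) is \(\bar\fa^{-1}\), since the different of \(E_n/F\) is principal. The projection to \(X\) is invariant under duality, so \(t(\bar\fa^{-1})=t(\fa)\). Finally \([B_n,X]\) has no \(2\)-torsion.
\end{proof}

\begin{definition}
The \emph{CM class} of a pair \((\Phi,\fa)\) of level \(n\) is
\[ [\Phi,\fa]=t(\fa)+\sum_{\phi\in\Phi}h(\phi)\in[B_n,Y]. \]
\end{definition}

By Propositions \ref{zarhin} and \ref{t}, the action of \(C_n\) on any Zarhin variety of \((\Phi,\fa)\) gives a map \(B_n\to L\KSp\) whose projection to \(Y\) is \(8[\Phi,\fa]\).

The groups \(\KU^*(B_n)\) are finitely generated over \(\Z_p\) in each degree. By \eqref{res} so are the groups \([\Sigma B_n,Y]\), and their \(\varprojlim^1\) vanishes. Hence \([B_\infty,Y]=\varprojlim[B_n,Y]\). An element \(x\in\Gamma_{E_\infty}\) gives a norm-compatible sequence of ideal classes, and so a map \(t(x):B_\infty\to X\). It depends only on the image of \(x\) in \(\Gal(H/E_\infty)\). Since \([\KU^+,Y]=0\), we may regard
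\[ \theta(x)=t(x)\circ\iota \]
as a map \(\KU^-\to X\). Similarly \(w\in\Gamma_\Q\) gives a compatible sequence of embeddings of the \(E_n\), and so a map \(h(w):B_\infty\to Y\). As \(w\) raises roots of unity to the power \(\chi(w)\), we have
\begin{equation}\label{adams}
h(w)\circ\iota=\psi^{\chi(w)}:\KU^-\to\KU^-_{w|_F}.
\end{equation}

\begin{proposition}\label{generate}
For \(j\geq1\), the elements \(\theta(x)(\beta^j)\) with \(x\in\Gamma_{E_\infty}\) generate \(\pi_{2j}X\).
\end{proposition}
\begin{proof}
We may assume that \(j\) is odd, and work in \(\pi_{2j}(X)/p=\pi_{2j}(X;\Z/p)\). The extension \(E_\infty/E_1\) is totally ramified, so \(\Gamma_{E_\infty}\to\Pic(R_1)\) is onto. By Proposition \ref{snaith} it suffices to show that the elements \(t(\fa)(\varepsilon^j)\), for \(\fa\in\Pic(R_1)\), generate. These are the projections to \(X\) of \(\tr(\beta_1^j\cdot([\fa]-1))\). Here \(\beta_1\in K_2(R_1;\Z/p)\) is the Bott element and
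\[ \tr:\pi_{2j}(LK(R_1);\Z/p)\to\pi_{2j}(LK(\cO);\Z/p) \]
is the transfer. The transfer is onto, because \(R_1\) is free of rank \(p-1\) over \(\cO\).

By Thomason's theorem \cite{Thomason}, multiplication by \(\beta_1^j\) identifies its source with
\[ \pi_0(LK(R_1);\Z/p)=\Z/p\oplus H^2(R_1[1/p],\mu_p). \]
The elements \([\fa]-1\) form the subgroup \(\Pic(R_1[1/p])/p\) of \(H^2\). The quotient of \(H^2\) by this subgroup embeds in \(\bigoplus_{v\mid p}\Z/p\) by the local invariants of the Brauer group.

Complex conjugation fixes every prime \(v\mid p\) of \(E_1\). So for any \(y\) in the displayed group, \(y-cy\) has the form \([\fa]-1\). Since \(\tr\circ c=\tr\), \(c\beta_1=-\beta_1\) and \(j\) is odd, we get
\[ 2\tr(\beta_1^jy)=\tr(\beta_1^j(y-cy)). \]
This proves the claim.
\end{proof}

\begin{theorem}\label{detect}
Let \(f:Y\to Y\) be a map with \(f\circ[\Phi,\fa]=0\) for all CM pairs of all levels. Then \(f\) is null.
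\end{theorem}
\begin{proof}
Comparing two pairs with the same type gives \(f\circ t(\fa)=0\). Comparing two types which differ at one place gives \(2f\circ h(\phi)=0\). In the limit, \(f\) kills the submodule \(N'\subset N\) generated by the \(\theta(x)\) and the \(h(w)\circ\iota\).

By Proposition \ref{generate} and \eqref{adams}, \(N'\) maps onto \(\pi_{2j}Y=N\otimes_{\Lambda,\chi^j}\Z_p\) for every \(j\geq1\). Each maximal ideal of \(\Lambda\) is the kernel of some \(\chi^j\bmod p\). Nakayama's lemma gives \(N'=N\), and Proposition \ref{resolution}(3) applies.
\end{proof}

\section{The Galois action}

To keep track of continuity we use condensed spaces and spectra \cite{CS}. Say that a condensed spectrum is \emph{of finite type} if it is connective and each homotopy group is a finitely generated \(\Z_p\)-module with its \(p\)-adic topology. Such a spectrum \(W\) is the limit of the discrete spectra \(\tau_{\leq m}(W/p^k)\), so it is determined by its underlying ordinary spectrum. For two such spectra, the \(i\)-th homotopy group of the internal mapping spectrum is the ordinary group \([\Sigma^iW,W']\), with a pro-\(p\) topology. We will use that open subgroups of \(\Gamma_\Q\) have \(p\)-cohomological dimension \(2\) \cite[\S8.3]{NSW}. Their continuous cohomology with pro-\(p\) coefficients thus vanishes above degree \(2\).

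The action comes from \'etale homotopy theory \cite{Friedlander}, as in \cite{FGV}. Let \(M_g\) be the \(p\)-completed \'etale homotopy type of \(\cA_{g,\Qb}\). It is an inverse limit of spaces with finitely many non-zero homotopy groups, all finite \(p\)-groups, on each of which \(\Gamma_\Q\) acts through a finite quotient. We form this limit in condensed spaces. For \(g\geq3\) the group \(\Sp_{2g}(\cO)\) is perfect and has finitely generated homology groups. By the comparison theorem, \(M_g\) is then the simply connected \(p\)-completion of \(B\Sp_{2g}(\cO)\).

By the K\"unneth formula, products of abelian varieties make \(\{0\}\sqcup\coprod_{g\geq3}M_g\) into a commutative monoid with an action of \(\Gamma_\Q\). Its group completion is \(\Z\times\varinjlim M_g\), and by homological stability the colimit is eventually constant on each homotopy group. The connected cover of the associated spectrum is \(\bK\). This makes \(\bK\) a condensed spectrum of finite type with an action of \(\Gamma_\Q\). We record its formal properties.

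\begin{itemize}
\item[(G1)] \emph{There is an equivariant map \(M_g\to\Omega^\infty\bK\) which is an isomorphism on \(H^m(-,\Z/p^k)\) for \(g\geq2m+5\).} Indeed, \(M_g\) maps to the \(g\)-th component of the group completion, which is a torsor under \(\Omega^\infty\bK\). The obstructions to trivialising it lie in \(H^{i+1}(\Gamma_\Q,\pi_i\bK)\) for \(i\geq2\), and these groups vanish.
\item[(G2)] \emph{The map \(r:\bK\to\bS\cn\) is equivariant for the trivial action on the target.} It is obtained by the same construction from the morphisms \(\cA_g\to B\mathrm{GL}_{2g}(\cO/\mathfrak l)\) which classify \(\mathfrak l\)-torsion. These are defined over \(\Q\) and compatible with products. In particular \(\Gamma_\Q\) acts on the fibre \(Y\cn\).
\item[(G3)] \emph{The homotopy class of \(u\) is fixed by \(\Gamma_\Q\),} since the action on the group \(\Z\) of components is trivial. So each \(\tau\in\Gamma_\Q\) acts diagonally on \(\bS\vee Y\), and as the identity on \(\bS\).
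\item[(G4)] \emph{We have \(\tau\circ[\Phi,\fa]=[\tau(\Phi,\fa)]\).} A Zarhin variety \(Z\) defines a morphism \(BC_{n,\Qb}\to\cA_{g,\Qb}\), whose conjugate by \(\tau\) is the morphism defined by \(\tau Z\). Since \(C_n\) is a constant group, \(\Gamma_\Q\) acts trivially on the \'etale homotopy type of the source. Now project to \(Y\) and divide by \(8\).
\end{itemize}

\begin{theorem}\label{galois}
The formulas (1) and (2) of Theorem \ref{formula} hold for every \(\tau\in\Gamma_\Q\). At finite level we have
\begin{equation}\label{finite}
\tau\circ h(\phi)=h(\tau\phi)+\tfrac12\big(t(a_\phi(\tau))-t(a_{\bar\phi}(\tau))\big).
\end{equation}
\end{theorem}
\begin{proof}
Written out, (G4) says that
\[ \tau\circ t(\fa)+\sum_{\phi\in\Phi}\tau\circ h(\phi)=t(\fa)+\sum_{\phi\in\Phi}\big(t(a_\phi(\tau))+h(\tau\phi)\big). \]
Subtracting the same identity for the trivial class gives \(\tau\circ t(\fa)=t(\fa)\). Let \(e_X\) be the idempotent of \(Y\) defining the summand \(X\). Then \((\tau-1)e_X\) kills every CM class, so it is null by Theorem \ref{detect}. Together with (G3) this proves (1).

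Subtracting instead the identity for the type in which \(\phi\) is replaced by \(\bar\phi\) gives \eqref{finite}. Let \(w\) be as in (2), put \(\phi=w|_{E_n}\), and choose \(w_\phi=w\). Then
\[ a_{\bar\phi}(\tau)^{-1}a_\phi(\tau)=\big(w_{\tau\phi}^{-1}c\,\tau\,cw\big)^{-1}w_{\tau\phi}^{-1}\tau w=c_w\,c_{\tau w}. \]
In the limit over \(n\) we obtain \(\tau\circ h(w)=h(\tau w)+\frac12t(c_wc_{\tau w})\). Composing with \(\iota\) and using \eqref{adams} gives (2).
\end{proof}

\section{A plectic action}

Theorem \ref{galois} concerns homotopy classes. To construct an action on complexes we have to make it coherent.

\begin{proposition}\label{lift}
Let \(G\subset\Gamma_\Q\) be open, and let \(W,W'\) be condensed spectra of finite type with an action of \(G\). If \([\Sigma W,W']=0\), then every \(G\)-invariant class in \([W,W']\) is represented by an equivariant map.
\end{proposition}
\begin{proof}
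The homotopy fixed point spectral sequence of the mapping spectrum has \(E_2^{s,i}=H^s(G,[\Sigma^iW,W'])\), which vanishes for \(s>2\). The only possible differential on \(E_2^{0,0}\) has target \(H^2(G,[\Sigma W,W'])=0\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Give \(\bS\cn\) and \(X\cn\) the trivial action. We have \([\Sigma\bS,L\KSp]=\pi_1\bK=0\), and \([\Sigma X,Y]=0\) by Proposition \ref{resolution}. By \eqref{cover}, Theorem \ref{galois} and Proposition \ref{lift}, the inclusions \(\bS\cn\to\bK\) and \(X\cn\to Y\cn\) can be made \(\Gamma_\Q\)-equivariant. The first gives an equivariant splitting \(\bK\simeq\bS\cn\vee Y\cn\). The second gives an equivariant cofibre sequence
\[ X\cn\to Y\cn\to Q\xrightarrow{\ \delta\ }\Sigma X\cn , \]
where the underlying spectrum of \(Q\) is \(\bigvee_\sigma\KU^-_\sigma\cn\).

By Theorem \ref{galois}, each \(\tau\in\Gamma_\Q\) carries the \(\sigma\)-summand of \(Q\) to the \(\tau\sigma\)-summand. Hence the idempotent belonging to the inclusion \(F\subset\Qb\) commutes with \(\Gamma_F\) up to homotopy. As \([\Sigma Q,Q]=0\), it is represented by a \(\Gamma_F\)-equivariant self-map of \(Q\). Let \(Q_1\) be the mapping telescope of this self-map. The \(\Gamma_F\)-equivariant map \(Q\to Q_1\) is adjoint to a \(\Gamma_\Q\)-equivariant map
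\[ Q\longrightarrow\Ind_{\Gamma_F}^{\Gamma_\Q}Q_1 . \]
This map respects the summands indexed by \(\Sigma_F\) and is an equivalence on each of them. Induction from an open subgroup is also left adjoint to restriction, so \(\delta\) corresponds to a \(\Gamma_F\)-equivariant map \(\delta_1:Q_1\to\Sigma X\cn\).

Let \(\Delta\subset\Gpl\) be the stabiliser of the coset \(\Gamma_F\). The map \(\gamma\mapsto\gamma(1)\) is a homomorphism \(\Delta\to\Gamma_F\), and it is the identity on \(\Delta\cap\Gamma_\Q=\Gamma_F\). Let \(\Delta\) act on \(Q_1\) through it. Because the action on \(X\cn\) is trivial, \(\delta_1\) is adjoint to a \(\Gpl\)-equivariant map
\[ \delta^{\mathrm{pl}}:\Ind_\Delta^{\Gpl}Q_1\longrightarrow\Sigma X\cn . \]
Since \(\Gpl=\Gamma_\Q\Delta\), its restriction to \(\Gamma_\Q\) is \(\delta\). The fibre of \(\delta^{\mathrm{pl}}\) is therefore \(Y\cn\), with an action of \(\Gpl\) extending that of \(\Gamma_\Q\). We let \(\Gpl\) act trivially on the remaining summand \(\bS\cn\) of \(\bK\).

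The \(\Z/p^k\)-cochains on \(\Omega^\infty\bK\) now form a complex with a continuous action of \(\Gpl\). Its cohomology groups are finite and discrete, so it defines an object of \(D^+(\Gpl,\Z/p^k)\). By (G1), its truncation is the required lift.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
Statement (1) holds by construction. For (2), observe that the subgroup of \(\Gpl\) which fixes the coset \(\sigma\) pointwise acts trivially on the \(\sigma\)-summand of \(\Ind_\Delta^{\Gpl}Q_1\), and on the restriction of \(\delta^{\mathrm{pl}}\) to that summand. It thus acts trivially on the fibre of this restriction, which is \((X\vee\KU^-_\sigma)\cn\). By \eqref{local} this subgroup contains \(\gamma_\sigma^{-1}\gamma\). Therefore
\begin{equation}\label{column}
\gamma|_{\KU^-_\sigma}=\gamma_\sigma|_{\KU^-_\sigma},
\end{equation}
and (2) follows from Theorem \ref{galois}, because \(\gamma(w)=\gamma_\sigma w\).

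Suppose that \(\gamma\) has trivial image in \(\Gal(H/F)^d\rtimes S_d\). Then \(\gamma(w)\in w\Gamma_H\) for all \(w\). In (2) we get \(\chi(\gamma(w))=1\) and \(c_wc_{\gamma(w)}\in\Gamma_H\), so \(\gamma\) is homotopic to the identity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Since \(\pi_{2j}\bS=0\), we have \(\pi_{2j}X=K_{2j}(\cO)\otimes\Z_p\), and the exact sequence is given by Theorem \ref{formula}. For \(\tau\in\Gamma_{E_\infty}\) and \(w=1\), we have \(c_wc_{\tau w}=(c\tau^{-1}c)\tau\), whose image in \(\Gal(H/E_\infty)\) is that of \(\tau^2\). So \(\tau-1\) sends the generator \(\beta^j\) of the corresponding summand to \(\theta(\tau)(\beta^j)\). Now apply Proposition \ref{generate}.
\end{proof}

The construction involved choices of equivariant representatives. We finish with a description of the resulting homotopy classes which involves only CM points.

\begin{theorem}\label{compat}
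For \(\gamma\in\Gpl\), the action of \(\gamma\) is the unique homotopy class of self-maps of \(Y\) such that
\[ \gamma\circ[\Phi,\fa]=[\gamma(\Phi,\fa)] \]
for all CM pairs of all levels.
\end{theorem}
\begin{proof}
Uniqueness is Theorem \ref{detect}. If \(\phi\) lies above \(\sigma\), then \(\gamma\) and \(\gamma_\sigma\) agree on \(w_\phi\) and on \(w_{\bar\phi}\). So \eqref{column} shows that \eqref{finite} holds with \(\gamma\) in place of \(\tau\). Summing over \(\Phi\), and using that \(\gamma\) fixes \(t(\fa)\), we find
\[ \gamma\circ[\Phi,\fa]=t(\fa)+\sum_{\phi\in\Phi}\big(h(\gamma\phi)+t(a_\phi(\gamma))\big)-\tfrac12\sum_{\phi\in\Sigma_{E_n}}t(a_\phi(\gamma)). \]
The last sum vanishes by Propositions \ref{full} and \ref{t}. What remains is \([\gamma(\Phi,\fa)]\).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Blake} C. Blake, \emph{A plectic Taniyama group}, arXiv preprint (2016).

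\bibitem{CDH} B. Calm\`es, E. Dotto, Y. Harpaz, F. Hebestreit, M. Land, K. Moi, D. Nardin, T. Nikolaus and W. Steimle, \emph{Hermitian K-theory for stable \(\infty\)-categories III: Grothendieck--Witt groups of rings}, arXiv:2009.07225.

\bibitem{Charney} R. Charney, \emph{A generalization of a theorem of Vogtmann}, J. Pure Appl. Algebra \textbf{44} (1987), 107--125.

\bibitem{CS} D. Clausen and P. Scholze, \emph{Lectures on condensed mathematics}, Bonn (2019).

\bibitem{DS} C. Davidescu and A. J. Scholl, \emph{Extensions in the cohomology of Hilbert modular varieties}, M\"unster J. Math. \textbf{13} (2020), 509--518.

\bibitem{DM} W. G. Dwyer and S. A. Mitchell, \emph{On the K-theory spectrum of a ring of algebraic integers}, K-Theory \textbf{14} (1998), 201--263.

\bibitem{FGV} T. Feng, S. Galatius and A. Venkatesh, \emph{The Galois action on symplectic K-theory}, Invent. Math. \textbf{230} (2022), 225--319.

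\bibitem{Friedlander} E. M. Friedlander, \emph{\'Etale homotopy of simplicial schemes}, Ann. of Math. Studies 104, Princeton (1982).

\bibitem{JP} Y. Jiang and L. Pan, \emph{Plectic Lie algebra action on Hilbert modular varieties}, arXiv:2609.34465.

\bibitem{Leonhardt} M. Leonhardt, \emph{Plectic Galois action on CM points and connected components of Hilbert modular varieties}, Bull. Lond. Math. Soc. \textbf{54} (2022).

\bibitem{LH1} S. D. Li-Huerta, \emph{The plectic conjecture over function fields}, preprint.

\bibitem{LH2} S. D. Li-Huerta, \emph{The plectic conjecture over local fields}, preprint.

\bibitem{Milne} J. S. Milne, \emph{The fundamental theorem of complex multiplication}, arXiv:0705.3446.

\bibitem{MvdK} B. Mirzaii and W. van der Kallen, \emph{Homology stability for symplectic groups}, arXiv:math/0110163.

\bibitem{Mitchell} S. A. Mitchell, \emph{K(1)-local homotopy theory, Iwasawa theory and algebraic K-theory}, in Handbook of K-theory, Springer (2005).

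\bibitem{Nekovar} J. Nekov\'a\v{r}, \emph{Hidden symmetries in the theory of complex multiplication}, in Algebra, arithmetic, and geometry II, Progr. Math. 270, Birkh\"auser (2009).

\bibitem{NS} J. Nekov\'a\v{r} and A. J. Scholl, \emph{Introduction to plectic cohomology}, Contemp. Math. \textbf{664} (2016), 321--337.

\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, second edition, Springer (2008).

\bibitem{Snaith} V. Snaith, \emph{Localized stable homotopy of some classifying spaces}, Math. Proc. Cambridge Philos. Soc. \textbf{89} (1981), 325--330.

\bibitem{Thomason} R. W. Thomason, \emph{Algebraic K-theory and \'etale cohomology}, Ann. Sci. \'Ecole Norm. Sup. \textbf{18} (1985), 437--552.

\bibitem{Weibel} C. Weibel, \emph{Algebraic K-theory of rings of integers in local and global fields}, in Handbook of K-theory, Springer (2005).

\bibitem{Zarhin} Yu. G. Zarhin, \emph{A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction}, Invent. Math. \textbf{79} (1985), 309--321.

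\end{thebibliography}
\end{document}
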